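\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\Add}{\mathsf{Add}}
\newcommand{\Drop}{\mathsf{Drop}}
\newcommand{\Remove}{\mathsf{Remove}}
\newcommand{\Plant}{\mathsf{Plant}}
\newcommand{\Oin}{\Omega_{\mathrm{in}}}
\newcommand{\Oout}{\Omega_{\mathrm{out}}}
\newcommand{\Uin}{U_{\mathrm{in}}}
\newcommand{\Uout}{U_{\mathrm{out}}}

\title{A sampling local lemma for the configuration model: uniform construction of random graphs under general local constraints}
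\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study random pairings of $N$ half-edges that must avoid an arbitrary family of forbidden patterns, each made of at most $k$ pairs. By the lopsided local lemma, such a pairing exists if the expected number of patterns at every half-edge is at most $c/k$. We prove that one can also sample it almost uniformly, and count approximately, if this bound survives the exposure of any $O(k\log N)$ pairs. If it survives linearly many exposures, the sample is exactly uniform. The algorithm imposes the constraints one half-edge at a time and makes $O(N)$ local repairs in expectation.

As a consequence, $d$-regular graphs of girth $\log_{d-1}n-O(\log\log n)$ can be sampled exactly uniformly in polynomial time, and almost all of them are nearly Ramanujan. We also obtain samplers for $H$-free regular graphs up to the critical density, for edge-coloured graphs with prescribed degrees and up to linearly many colours, and for Latin transversals.
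\end{abstract}

\tableofcontents

\section{Introduction}

The configuration model \cite{BC,Bol} reduces the study of graphs with prescribed degrees to that of a random perfect matching of half-edges. Simple graphs come from the matchings that avoid two small patterns, the loop and the double edge, and much of the literature on sampling asks how to avoid these without creating a bias. McKay and Wormald \cite{MW} removed them by switchings. This gives an exactly uniform sampler for graphs with $m$ edges and maximum degree $O(m^{1/4})$; see \cite{GW,AGW} for later developments. Steger and Wormald \cite{SW} and Bayati, Kim and Saberi \cite{BKS} add pairs one at a time and never create these patterns, which is asymptotically uniform for small degrees. Very recently, polynomial-time samplers for simple and bipartite graphs with any degree sequence have been obtained from the switch chain \cite{FQW,OAI}.

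Many models forbid more than loops and double edges. Kryven, Versendaal and de Vries \cite{KVV} treat patterns of one or two pairs in a common framework that includes oriented and edge-coloured graphs. Their iterative process is asymptotically uniform when a parameter $M$, which measures how many pairs can be blocked locally, is $O(m^{1/2}/(\log m)^2)$. However, admissible matchings continue to exist until $M$ has order $m$.

For larger patterns, the gap between existence and sampling is wider. Erd\H os and Sachs \cite{ErS} showed that $d$-regular graphs on $n$ vertices can have girth about $\log_{d-1}n$, and Linial and Simkin \cite{LS} reach $(1-\varepsilon)\log_{d-1}n$ by a random greedy process. Yet the only uniform sampler that we know of is rejection, which takes polynomial time only up to girth $O(\log\log n)$.

\paragraph*{General local constraints.}
We address both gaps with one theorem. Forbid an arbitrary family of partial matchings on $N$ half-edges, each with at most $k$ pairs. Call the expected number of forbidden patterns through a half-edge its \emph{load}. The lopsided local lemma of Erd\H os and Spencer \cite{ESp}, in its form for matchings \cite{LuS,LMS}, shows that all patterns can be avoided if every load is at most $c/k$.

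Our main result, Theorem~\ref{thm:main}, says that the same bound, with a smaller absolute constant $c$, is enough for sampling and approximate counting, provided that it remains true after any $O(k\log N)$ pairs have been exposed. Some requirement of this kind is necessary, by Proposition~\ref{prop:hard}. In the framework of \cite{KVV}, the theorem extends the range to $M\le cm$ and replaces asymptotic uniformity by exact uniformity. It also applies to patterns of unbounded size, such as cycles of logarithmic length.

\paragraph*{Earlier work on the local lemma.}
Algorithmic versions of the lopsided local lemma \cite{HS,HV} find an admissible matching, but not a uniform one. For independent variables there is an extensive theory of sampling, including \cite{Moi,HWY,WY}. It works under conditions of the form $pD^a\lesssim1$, where $p$ bounds the probability of a pattern and $D$ bounds the number of patterns overlapping it. In general one needs $a\ge2$ \cite{BGGGS}. He, Qiu and Sun \cite{HQS} carried this theory over to permutations, with a larger exponent.

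Such conditions are too strong for our purpose. For patterns of two pairs in the configuration model, $p$ has order $N^{-2}$. Then $pD^2=O(1)$ forces the expected total number of violations to be bounded, and rejection already works. We allow linearly many violations.

\paragraph*{Structure of the paper and proof techniques.}
Section~\ref{sec:results} lists the consequences for particular families and can be read on its own. Section~\ref{sec:space} introduces loads and the outer loop of the algorithm. Section~\ref{sec:main} states the main theorem, Section~\ref{sec:app} derives the applications, and Section~\ref{sec:proof} contains the main proof.

The algorithm always holds an exactly uniform sample for some subfamily of the constraints. When a new constraint turns out to be violated, the sample is still uniform given the pairs of that constraint. We compare this situation with the one in which the same number of random pairs is given instead. Once the constraints at the half-edges involved are switched off, the two differ only by a relabelling. A repair therefore reduces to switching a few constraints off and on, which calls for less than one further repair on average. The probabilities needed along the way are ratios of unknown counts. We never compute them. We simulate them by coin tosses obtained from the current sample, and restore the sample after each toss.

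Several ingredients have precedents for independent variables. Wang and Yin \cite{WY} couple distributions recursively, one constraint at a time. Reusing a sample after a rejection is the idea behind the randomness recycler of Fill and Huber \cite{FH}. Anand and Jerrum \cite{AJ} obtain exact samples from a subcritical recursion, and He, Wang and Yin \cite{HWY} use Bernoulli factories in such a recursion. The new points here are the relabelling step, which deals with the dependence in a perfect matching, and an analysis that only involves conditional loads.

\section{Sampling Various Types of Graphs}\label{sec:results}

We say that a finite set of objects can be \emph{sampled and counted with error $\delta$} if there are two randomised algorithms as follows.
\begin{itemize}
\item The first runs in expected polynomial time, and its output is within total variation distance $\delta$ of uniform.
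\item The second, given $\varepsilon\in(\delta,1)$, runs in expected time polynomial in the input size and $1/\varepsilon$. With probability at least $3/4$, it returns the number of objects up to a factor $1\pm\varepsilon$.
\end{itemize}
Error $0$ thus means an exactly uniform sampler together with a fully polynomial approximation scheme. In every theorem below, the set in question is non-empty.

\begin{remark}
The letter $c$ denotes a small positive absolute constant, which may differ between theorems. In running times, a uniform random number and an arithmetic operation on real numbers, including exponentiation, each cost one step.
\end{remark}

\subsection{Graphs and hypergraphs of large girth}

\begin{theorem}\label{thm:girth}
Consider a degree sequence with even sum $N$ and entries at most $\Delta$, where $\Delta\ge3$, and put $\beta:=\Delta-1$. Suppose that $g\ge2$ and
\[
g^2\beta^g\le cN .
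\]
Then the simple graphs with this degree sequence and no cycle of length at most $g$ can be sampled and counted with error $0$. The same holds for bipartite graphs whose prescribed degrees on the two parts each sum to $N/2$ and are at most $\Delta_1$ and $\Delta_2$, with $\beta:=\sqrt{(\Delta_1-1)(\Delta_2-1)}\ge\sqrt2$.
\end{theorem}

For $d$-regular graphs with $d$ fixed, this allows $g=\log_{d-1}n-2\log_{d-1}\log n-O(1)$. The enumeration formula of McKay, Wormald and Wysocka \cite{MWW} requires $(d-1)^{2g-1}=o(n)$, which is half of this range. The sampler of Bayati, Montanari and Saberi \cite{BMS} is for fixed $g$ and does not prescribe degrees.

Applied to incidence graphs, the bipartite statement covers hypergraphs. For instance, it gives an exactly uniform sampler for linear $r$-uniform $d$-regular hypergraphs with $d$ up to a constant times $n/r^2$.

Our sampler changes few edges of the initial configuration, and this has structural consequences.

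\begin{theorem}\label{thm:ram}
Fix $d\ge3$, and let $g=g(n)\ge2$ satisfy $g^2(d-1)^g=o(n)$. Let $G$ be uniformly random among the $d$-regular graphs on $n$ vertices with no cycle of length at most $g$, where $dn$ is even. With probability $1-o(1)$, every eigenvalue of $G$ except the largest has absolute value at most $2\sqrt{d-1}+o(1)$.
\end{theorem}

This does not follow from Friedman's theorem \cite{Fri} by conditioning, since the girth condition can have probability $\exp(-n^{1-o(1)})$. Paredes \cite{Par} obtained nearly Ramanujan graphs of girth $\Omega(\log n)$ from a non-uniform distribution.

\subsection{Regular graphs without a given subgraph}

For a graph $H$ with at least three vertices, put $m_2(H):=(e(H)-1)/(v(H)-2)$. The graph is \emph{strictly $2$-balanced} if this ratio is smaller for every proper subgraph with at least three vertices. Cliques and cycles are examples.

\begin{theorem}\label{thm:H}
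Let $H$ be strictly $2$-balanced with minimum degree at least two. There are $c_H,\eta>0$ such that the following holds for large $n$. If $dn$ is even and $1\le d\le c_Hn^{1-1/m_2(H)}$, then the $H$-free $d$-regular graphs on $n$ vertices can be sampled and counted with error $\exp(-n^\eta)$.
\end{theorem}

The bound on $d$ is the density at which a typical edge of a random graph begins to lie in a copy of $H$. Jenssen, Perkins, Potukuchi and Simkin \cite{JPPS} reached this density for triangles in the binomial random graph, without degree constraints. For triangles, Theorem~\ref{thm:girth} gives error $0$ when $d$ is at most a constant times $\sqrt n$. The structure of denser triangle-free regular graphs is studied in \cite{DG}.

\subsection{Edge-coloured and oriented graphs}

Suppose that each colour $j=1,\dots,\chi$ is either undirected, with a prescribed degree sequence, or directed, with prescribed out- and in-degrees. Let $m_j\ge1$ be its number of edges and $\Delta_j$ its maximum total degree. Let $D$ be the maximum degree of a vertex summed over all colours. In each colour, every vertex may also have up to $x_{\max}$ forbidden neighbours. A \emph{realisation} is a coloured graph with these degrees that has no loop, no forbidden edge, and at most one edge between any two vertices.

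\begin{theorem}\label{thm:col}
Put $m:=\sum_jm_j$ and $m_{\min}:=\min_jm_j$. If $\Delta_j(D+x_{\max})\le cm_j$ for all $j$, then the realisations can be sampled and counted with error $6m\,e^{-m_{\min}/8}$. If $\chi=1$, the error is $0$.
\end{theorem}

For one colour this allows $\Delta_1$ and $x_{\max}$ of order $m^{1/2}$, compared with $m^{1/4}/\log m$ in \cite{KVV}. At this order realisations may cease to exist. If every colour is a perfect matching on $n$ vertices, the theorem allows linearly many colours, whereas the error bound of \cite{KVV} tends to zero only for $\chi=o((n/\log n)^{1/3})$.

\subsection{Latin transversals}

A \emph{Latin transversal} of an $n\times n$ array is a set of $n$ cells with distinct rows, columns and symbols. Erd\H os and Spencer \cite{ESp} proved that one exists if no symbol occurs more than a small constant times $n$ times.

\begin{theorem}\label{thm:latin}
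Let $n$ be large. Suppose that every symbol of an $n\times n$ array occurs at most $cn$ times in total, and at most $b$ times in any row or column. Then its Latin transversals can be sampled and counted with error $6n\,e^{-cn/(2b)}$. If $b=1$, the error is $0$.
\end{theorem}

The error tends to zero for $b$ up to a constant times $n/\log n$.

\section{The Configuration Space and the Repair Process}\label{sec:space}

\subsection{Constraints and loads}

\begin{definition}[Configuration space]
A \emph{configuration space} is a set $W$ of $N\ge2$ half-edges, partitioned into \emph{blocks}. Each block is either \emph{plain} and of even size, or \emph{bipartite} and split into two \emph{sides} of equal size. A \emph{pair} consists of two half-edges of one block, on opposite sides if the block is bipartite. A \emph{matching} is a set of disjoint pairs. Its \emph{type} records how many pairs it has in each block.
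\end{definition}

We write $V(S)$ for the set of half-edges covered by a matching $S$. We say that $S$ \emph{meets} $A\subseteq W$ if $V(S)\cap A\ne\emptyset$, and that $S$ is \emph{perfect} if $V(S)=W$.

Usually $S$ is a set of pairs that have been exposed, and the half-edges outside $V(S)$ are then called \emph{free}. For a matching $R$ on the free half-edges, let $p_S(R)$ be the probability that a uniformly random perfect matching containing $S$ also contains $R$. It is a product of $|R|$ explicit factors, and it depends on $R$ only through its type.

Throughout, $\cC$ is a family of non-empty matchings, called \emph{constraints}, each with at most $k$ pairs. A matching is \emph{feasible} for $\cD\subseteq\cC$ if it contains no member of $\cD$. We write
\[
\Omega(\cD,S):=\{X\supseteq S: X\text{ is perfect and feasible for }\cD\}.
\]
Its size is $Z(\cD,S)$, and the uniform distribution on it is $U(\cD,S)$. For $A\subseteq W$, let $\cD-A$ consist of the members of $\cD$ that do not meet $A$.

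\begin{definition}[Load]
A \emph{residual} at $x\in W$ given $S$ is a non-empty set of the form $C\setminus S$, where $C\in\cC$ covers $x$ and $C\cup S$ is a matching. The \emph{load} of $x$ given $S$ is the sum of $p_S(R)$ over the distinct residuals $R$ at $x$. The family $\cC$ is \emph{$(\lambda,L)$-light} if every half-edge has load at most $\lambda$ given any matching $S$ with $|S|\le L$.
\end{definition}

Here $x$ need not be free and $S$ need not be feasible. The load is at most the expected number of constraints that cover $x$, are not contained in $S$, and appear in a uniformly random completion of $S$.

\begin{example}\label{ex:KVV}
The framework of \cite{KVV} has one block with $N=2m$, a set of forbidden pairs, and an equivalence relation on pairs. The constraints are the forbidden pairs and the sets of two disjoint, equivalent, non-forbidden pairs. The parameter $M$ of \cite{KVV} bounds each of the following:
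\begin{itemize}
\item the number of forbidden pairs at a half-edge;
\item the number of constraints of size two containing a given pair;
\item the number of pairs at a half-edge that form a constraint with some pair of a given matching.
\end{itemize}
Let $|S|\le m/2$. A free half-edge then has at most $2M$ residuals of size one and at most $2mM$ of size two. A covered half-edge has at most $M$ residuals, all of size one. Hence the family is $(O(M/m),m/2)$-light.
\end{example}

The family $\cC$ may be too large to list, so we access it as follows.

\begin{definition}[Checkable family]
The family $\cC$ is \emph{$Q$-checkable} if a deterministic algorithm, given a half-edge $x$ and look-up access to the partners in a matching $Y$, lists in at most $Q$ steps all constraints that cover $x$ and are contained in $Y$.
\end{definition}

\subsection{The local lemma}

The following is a standard form of the lopsided local lemma \cite{ESp,LuS,LMS}. We include the short proof.

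\begin{lemma}\label{lem:lll}
Let $\cC$ be $(\lambda,L)$-light with $k\lambda\le1/16$. Let $\cD\subseteq\cC$, and let $S$ be feasible for $\cD$ with $|S|\le L$. Then
\begin{enumerate}[(i)]
\item $Z(\cD,S)\ge(1-2\lambda|A|)\,Z(\cD-A,S)$ for every $A\subseteq W$;
\item $Z(\cD,S\cup R)\le2p_S(R)\,Z(\cD,S)$ for every matching $R$ of at most $k$ pairs on the free half-edges;
\item $Z(\cD,S)\ge(1-2\lambda)^N Z(\emptyset,S)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove (i) and (ii) together by induction on $|\cD|$. Part (i) is trivial if $\cD-A=\cD$. Otherwise, every matching in $\Omega(\cD-A,S)\setminus\Omega(\cD,S)$ contains a residual at some $x\in A$. By (ii) for the smaller family $\cD-A$, there are at most $2\lambda|A|\,Z(\cD-A,S)$ such matchings.

For (ii), put $A:=V(R)$. Given a perfect matching $X\supseteq S$, insert the pairs of $R$ one after another. To insert a missing pair $xy$, replace the current pairs $xx'$ and $yy'$ by $xy$ and $x'y'$. Each insertion is a map with fibres of equal size, because it can be reversed once the old partner of $x$ is specified. So every perfect matching containing $S\cup R$ has exactly $1/p_S(R)$ preimages $X$.

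Pairs of $X$ that avoid $A$ survive the insertions. Hence $X$ is feasible for $\cD-A$ whenever its image is, and
\[
Z(\cD,S\cup R)\le Z(\cD-A,S\cup R)\le p_S(R)\,Z(\cD-A,S).
\]
Now apply (i) with $|A|\le2k$. Finally, (iii) follows by applying (i) to one half-edge at a time.
\end{proof}

\subsection{The repair process}

The algorithm is built from two operations, which we call \emph{sweeps}. Both take a family $\cD\subseteq\cC$, a matching $S$ feasible for $\cD$ and a set $A\subseteq W$, and both modify a current perfect matching. They will have the following properties.
\begin{itemize}
\item $\Add(\cD,S,A)$ expects an input with law $U(\cD-A,S)$. It returns a bit, which is $1$ exactly if the input is feasible for $\cD$. Given this bit, its output has law $U(\cD,S)$.
\item $\Drop(\cD,S,A)$ expects an input with law $U(\cD,S)$. Its output has law $U(\cD-A,S)$.
\end{itemize}
We construct the sweeps in Section~\ref{sec:proof}.

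\begin{definition}[Repair process]\label{def:process}
Write $W=\{x_1,\dots,x_N\}$ and $\cC_i:=\cC-\{x_{i+1},\dots,x_N\}$, so that $\cC_0=\emptyset$ and $\cC_N=\cC$. Start with a uniformly random perfect matching. For $i=1,\dots,N$, apply $\Add(\cC_i,\emptyset,\{x_i\})$.
\end{definition}

Since $\cC_i-\{x_i\}=\cC_{i-1}$, the matching has law $U(\cC_i,\emptyset)$ after step $i$.

\section{Main Results}\label{sec:main}

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. Let $\cC$ be a $(\lambda,L)$-light, $Q$-checkable family of constraints with at most $k$ pairs each, and suppose that
\[
k\lambda\le c .
\]
Put $h:=\lfloor L/k\rfloor$. Then feasible perfect matchings exist, and the following hold.
\begin{enumerate}[(i)]
\item In expected time $N(kQ)^{O(1)}$, one can generate an output within total variation distance $Ne^{-h}$ of a uniformly random feasible perfect matching.
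\item If $h\ge\log N+\lambda N/100$, then the output can be made exactly uniform with the same bound on the time. The algorithm starts from a uniformly random perfect matching, and in expectation only $O(1+k\lambda N)$ pairs of the output lie outside it.
\item Let $0<\varepsilon<1$, and suppose that $\varepsilon\ge Ne^{-h}$ or that the condition of (ii) holds. In expected time $\varepsilon^{-2}N^2(kQ)^{O(1)}$, one can compute a number that, with probability at least $3/4$, is within a factor $1\pm\varepsilon$ of the number of feasible perfect matchings.
\end{enumerate}
\end{theorem}

By Example~\ref{ex:KVV}, part (ii) applies to the framework of \cite{KVV} whenever $M/m$ is at most a small absolute constant.

For $L=0$, lightness is just the hypothesis of the local lemma. This alone is not enough, however small the load is.

\begin{proposition}\label{prop:hard}
Fix $\lambda>0$. Unless $\mathrm{NP}=\mathrm{RP}$, there is no fully polynomial randomised approximation scheme for the number of feasible perfect matchings of an explicitly listed $(\lambda,0)$-light family with $k=2$.
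\end{proposition}

\begin{remark}
We do not know whether a value of $L$ depending only on $k$ would suffice. This is the reason for the parameter $b$ in Theorem~\ref{thm:latin}. The constant $c$ given by our proof is extremely small, and we do not claim that the algorithm is practical.
\end{remark}

\section{Applying the Main Results to Sampling Graphs}\label{sec:app}

In each application, every object corresponds to the same number of feasible perfect matchings, and $Q$ is polynomial in the input size by direct search. So it suffices to bound the loads.

\subsection{Large girth: Proof of Theorem~\ref{thm:girth}}

We use one block, plain or bipartite. The constraints are the sets of $\ell\le g$ pairs that form a cycle, including loops and double edges. Thus $k=g$. The hypothesis gives $g=O(\log N)$ and, as $c$ is small, forces $N$ to be large. Put $L:=N/8$, and fix a half-edge $x$ and a matching $S$ with $|S|\le L$.

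Write a cycle through $x$ as $x_1y_1,\dots,x_\ell y_\ell$, where $x_1=x$ and where $y_j$ and $x_{j+1}$ are different half-edges of one vertex, with indices taken modulo $\ell$. Suppose that the cycle is not contained in $S$, and let $i$ be the largest index with $x_iy_i\notin S$. We record
\begin{itemize}
\item for $j<i$, the position of $x_{j+1}$ among the other half-edges at the vertex of $y_j$;
\item for $j\ge i$, the position of $y_j$ among the other half-edges at the vertex of $x_{j+1}$.
\end{itemize}
For given $\ell$ and $i$ there are at most $\beta^\ell$ records.

Fix a record. Walking backwards from $x$ along pairs of $S$ determines $y_i$. Walking forwards, and exposing at most $i-1$ further pairs, determines $x_i$. For the cycle to appear, $x_i$ must still be unexposed and must be paired with $y_i$. This has conditional probability at most $1/(N/2-L-g)\le4/N$. Since $\beta\ge\sqrt2$, the load is at most
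\begin{equation}\label{eq:girthload}
\frac4N\sum_{\ell\le g}\ell\beta^\ell\le\frac{16g\beta^g}{N}=:\lambda .
\end{equation}
Thus $k\lambda\le16c$. Also $h\ge N/(8g)-1\ge\log N+\lambda N/100$, so Theorem~\ref{thm:main}~(ii) and~(iii) apply.\hfill$\square$

\subsection{Eigenvalues: Proof of Theorem~\ref{thm:ram}}

Put $\kappa:=\sqrt{d-1}$ and fix $0<\varepsilon<1$. Run the exact sampler twice from the same initial matching, once with parameter $g$ and once with parameter $2$. This couples $G$ with a uniformly random simple $d$-regular graph $G'$. Let $B$ be the set of vertices incident with an edge that lies in only one of the two graphs. By Theorem~\ref{thm:main}~(ii) and \eqref{eq:girthload}, we have $|B|=o(n)$ with high probability.

Let $A$ and $A'$ be the adjacency matrices. By Friedman's theorem \cite{Fri,Bor}, with high probability all eigenvalues of $A'$ except the largest have absolute value at most $2\kappa+\varepsilon$.

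\emph{Small sets are sparse.} Applying Lemma~\ref{lem:lll}~(ii) one pair at a time shows that the matching behind $G$ contains any $t\le N/8$ given pairs with probability at most $(4/N)^t$, where $N=dn$. Let $s\le\delta n$ with $\delta$ small, and put $t:=\lceil(1+\varepsilon)s\rceil$. The expected number of sets of $s$ vertices spanning at least $t$ edges is at most
\[
\binom ns\binom{d^2s^2}{t}\Big(\frac4{dn}\Big)^t\le\Big(\frac{en}s\Big)^s\Big(\frac{4eds}n\Big)^{(1+\varepsilon)s}\le\big(C(s/n)^\varepsilon\big)^s,
\]
where $C=C(d)$. For $\delta=\delta(d,\varepsilon)$ small enough, the sum over $s\le\delta n$ is $o(1)$. So we may assume that every set of $s\le\delta n$ vertices spans at most $(1+\varepsilon)s$ edges.

\emph{Vectors with small support.} Let $f$ be supported on a set $Y$ of at most $\delta n$ vertices. We use an orientation argument, as in \cite{Hay}. By the max-flow min-cut theorem, each edge inside $Y$ can split a unit mass between its ends so that each vertex $u$ receives a total $a_u\le1+\varepsilon$. If $uv$ gives $\theta$ to $u$, then
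\[
2|f_uf_v|\le\theta(\kappa f_u^2+f_v^2/\kappa)+(1-\theta)(\kappa f_v^2+f_u^2/\kappa).
\]
Summing over the edges gives
\begin{equation}\label{eq:small}
|f^{\mathsf T}Af|\le\sum_u\Big(\kappa a_u+\frac{d-a_u}\kappa\Big)f_u^2\le(2+\varepsilon)\kappa\|f\|^2 .
\end{equation}

\emph{General vectors.} Let $f$ be a unit vector orthogonal to $\mathbf 1$, and fix an integer $r\ge1$. We split $f$ by the usual localisation formula. Put
\[
\phi_v:=\tfrac\pi2\min\{1,\operatorname{dist}_G(v,B)/r\},\qquad f_1:=f\cos\phi,\qquad f_2:=f\sin\phi,
\]
so that $\|f_1\|^2+\|f_2\|^2=1$. Then
\[
|f^{\mathsf T}Af-f_1^{\mathsf T}Af_1-f_2^{\mathsf T}Af_2|=\Big|\sum_{u,v}A_{uv}f_uf_v\big(1-\cos(\phi_u-\phi_v)\big)\Big|\le\frac{2d}{r^2}.
\]
Both $f_1$ and $f-f_2$ are supported on at most $d^r|B|=o(n)$ vertices. So \eqref{eq:small} applies to $f_1$, and $\langle f_2,\mathbf 1\rangle=\langle f_2-f,\mathbf 1\rangle=o(\sqrt n)$. Since $f_2$ vanishes on $B$,
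\[
|f_2^{\mathsf T}Af_2|=|f_2^{\mathsf T}A'f_2|\le(2\kappa+\varepsilon)\|f_2\|^2+o(1).
\]
Altogether $|f^{\mathsf T}Af|\le(2+\varepsilon)\kappa+2d/r^2+o(1)$, uniformly in $f$. As $\varepsilon$ and $r$ are arbitrary, the theorem follows.\hfill$\square$

\subsection{A forbidden subgraph: Proof of Theorem~\ref{thm:H}}

The constraints are the loops, the double edges, and the sets of pairs that form a copy of $H$. Thus $k=e(H)$ and $N=dn$. Put $L:=n^{2\eta}$. By \eqref{eq:girthload}, loops and double edges contribute $O(d/n)=o(1)$ to each load. For $F\subseteq H$ without isolated vertices, put
\[
\mu_F:=n^{v(H)-v(F)}(d/n)^{e(H)-e(F)} .
\]

Consider the copies of $H$ that cover $x$ and are not contained in $S$. Classify them by the edge $e_0$ of $H$ that uses $x$, and by the subgraph $F$ formed by $e_0$ and the edges that lie in $S$. For one class we have the following bounds.
\begin{itemize}
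\item The edges of $F$ other than $e_0$ can be placed in at most $(2L)^{e(F)-1}$ ways.
\item If $x$ is covered by $S$, then $e_0$ is determined. Otherwise its other end has at most $dn$ choices, each of probability at most $2/N$.
\item The vertices outside $F$ have at most $n^{v(H)-v(F)}$ choices.
\item Each edge outside $F$ then has at most $d^2$ choices of a pair, each of probability at most $2/N$.
\end{itemize}
So the class contributes $O(L^{e(F)-1}\mu_F)$ to the load, with a constant depending only on $H$.

If $F$ is a single edge, then $\mu_F\le c_H^{e(H)-1}$. If $2\le e(F)<e(H)$, then
\[
\mu_F\le n^{-(v(F)-2)+(e(F)-1)/m_2(H)},
\]
and the exponent is negative by strict balance. If $F=H$, then $x$ is free. The other end of $e_0$ lies on another edge of $H$, so its vertex is already determined, and the contribution is $O(L^{e(H)}/n)$.

For $c_H$ and $\eta$ small enough and $n$ large, every load is therefore at most $c/k$, and $Ne^{-h}\le\exp(-n^\eta)$.\hfill$\square$

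\subsection{Edge-coloured graphs: Proof of Theorem~\ref{thm:col}}

We use one block for each colour, bipartite if the colour is directed. The constraints are the loops, the forbidden edges, and the sets of two pairs joining the same two vertices. Put $L:=m_{\min}/4$. Given $S$ and at most one further pair, a free half-edge of colour $j$ is paired into a specified vertex with probability at most $2\Delta_j/m_j\le2c/(D+x_{\max})$.

Let $x$ be a half-edge at the vertex $u$. Suppose first that $x$ is free. It may form a loop, or a forbidden edge, or it may go to the same vertex as one of the at most $D-1$ other half-edges at $u$. Exposing that other half-edge first shows that the load of $x$ is at most $2c$. If instead $S$ pairs $x$ into the vertex $v$, then each residual at $x$ pairs one of at most $D$ free half-edges at $u$ into $v$. The load is again at most $2c$.

So the family is $(2c,L)$-light, with $k=2$, $N=2m$ and $h=\lfloor m_{\min}/8\rfloor$. If $\chi=1$, the condition of Theorem~\ref{thm:main}~(ii) holds, because $m\ge1/c$ is large.\hfill$\square$

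\subsection{Latin transversals: Proof of Theorem~\ref{thm:latin}}

We use one bipartite block whose sides are the rows and the columns. The constraints are the sets of two cells with equal symbols, in different rows and columns. Put $L:=cn/b$. A free row or column has at most $Lb=cn$ residuals of size one and at most $cn^2$ of size two. A covered one has at most $cn$ residuals, all of size one. Hence the family is $(3c,L)$-light, with $N=2n$ and $h=\lfloor cn/(2b)\rfloor$. For $b=1$ and large $n$, we have $h\ge\log(2n)+6cn/100$, as Theorem~\ref{thm:main}~(ii) requires.\hfill$\square$

\section{Proofs of Main Results}\label{sec:proof}

We assume the hypotheses of Theorem~\ref{thm:main}, with $c\le1/25$. We first build repairs from sweeps, and then sweeps from repairs. Finally, we show that this recursion is subcritical.

One convention is used throughout. When we state the law of the current matching during a procedure, we do not condition on anything that happened inside the procedures it has called. A procedure sees only their output matchings and returned bits. All random choices use fresh randomness.

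\subsection{Coins}

An \emph{$a$-coin} is a source of independent bits with mean $a$, where $a$ need not be known. We use Huber's Bernoulli factory \cite{Hub}. For known $C>1$ and $\varepsilon>0$ with $Ca\le1-\varepsilon$, it simulates a toss of a $Ca$-coin with an expected number of at most $9.5C/\varepsilon$ tosses of an $a$-coin. The following consequence is of a standard kind; compare \cite{HWY}.

\begin{lemma}\label{lem:quot}
Given an $a$-coin and a $b$-coin with $b\ge1/15$ and $a\le b/2$, one can simulate a toss of an $(a/b)$-coin with $O(1)$ tosses in expectation.
\end{lemma}

\begin{proof}
A fair choice between the $a$-coin and the complement of the $b$-coin has mean $(1-b+a)/2$. Since $1-b+a\le29/30$, we may double this mean and take the complement, which gives a $(b-a)$-coin.

Now repeatedly choose between the $a$-coin and the $(b-a)$-coin with equal probabilities and toss the chosen one, until a toss shows $1$. Return $1$ if that toss came from the $a$-coin. This happens with probability $a/b$, and the expected number of rounds is $2/b\le30$.
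\end{proof}

\subsection{Repairs from sweeps}

Let $\cE\subseteq\cC$ and $C\in\cC\setminus\cE$, and let $S$ be a matching with $|S|\le L-k$. We call $C$ \emph{active} for $(\cE,S)$ if $C\not\subseteq S$ and $S\cup C$ is a matching that is feasible for $\cE$. In that case, put
\[
R:=C\setminus S,\qquad p:=p_S(R),\qquad \tau:=1-e^{-7p},\qquad \cE^+:=\cE\cup\{C\}.
\]
Since $p\le\lambda\le1/25$, we have $6p\le\tau\le7p$. The set $\Omega(\cE,S)$ is the disjoint union of
\[
\Oin:=\Omega(\cE,S\cup R)\qquad\text{and}\qquad\Oout:=\Omega(\cE^+,S),
\]
both of which are non-empty by Lemma~\ref{lem:lll}. Let $\Uin$ and $\Uout$ be their uniform distributions, and put $r:=|\Oin|/Z(\cE,S)$. By Lemma~\ref{lem:lll}~(ii), $r\le2p$.

\begin{lemma}\label{lem:repair}
Let $C$ be active for $(\cE,S)$. Suppose that sweeps are available for all exposed matchings with at most $|S|+k$ pairs. Then there are two procedures, which we call \emph{repairs}:
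\begin{itemize}
\item $\Remove$ turns an input with law $\Uin$ into an output with law $\Uout$;
\item $\Plant$ turns an input with law $\Uout$ into an output with law $\frac r\tau\Uin+(1-\frac r\tau)\Uout$.
\end{itemize}
Each repair calls at most $K$ sweeps in expectation, where $K\ge1$ is an absolute constant. Every such sweep has $|A|\le4k$ and receives the input law that it expects. Outside these sweeps, a repair changes at most $4k$ pairs per sweep called.
\end{lemma}

\begin{proof}
Let $\cT$ be the set of matchings on the free half-edges that have the same type as $R$. For $T\in\cT$, put
\[
A_T:=V(R)\cup V(T),\qquad \Omega_T:=\Omega(\cE^+,S\cup T),\qquad \rho_T:=|\Omega_T|/|\Oin| .
\]
Every perfect matching that contains $S$ contains exactly $p|\cT|$ members of $\cT$. So the mean of $\rho_T$ over $\cT$ is $\rho:=p|\Oout|/|\Oin|$. Using $r\le2p$, we get
\begin{equation}\label{eq:rho}
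r=\frac p{p+\rho},\qquad \rho=\frac{p(1-r)}r\ge\frac13 .
\end{equation}

\emph{Step 1: relabelling.} Choose a permutation $\pi_T$ of $A_T$ that preserves blocks and sides and maps $R$ to $T$, and extend it by the identity. It fixes every pair that avoids $A_T$, and it sends pairs that meet $A_T$ to pairs that meet $A_T$. Since $C$ meets $A_T$, we have $\cE^+-A_T=\cE-A_T$. Hence $\pi_T$ is a bijection
\[
\Omega(\cE-A_T,S\cup R)\longrightarrow\Omega(\cE^+-A_T,S\cup T).
\]
Let $Z_T$ be the common size of these two sets, and put
\[
a_T:=|\Omega_T|/Z_T,\qquad b_T:=|\Oin|/Z_T .
\]
Then $\rho_T=a_T/b_T$ and $a_T\le1$. Lemma~\ref{lem:lll}~(i), with the exposed matching $S\cup R$, gives $b_T\ge1-8k\lambda\ge1/2$. In particular, $\rho\le2$.

If $S\cup T$ is feasible for $\cE^+$, we can pass from $\Uin$ to the uniform distribution on $\Omega_T$ by applying
\begin{equation}\label{eq:forward}
\Drop(\cE,S\cup R,A_T),\qquad\pi_T,\qquad\Add(\cE^+,S\cup T,A_T).
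\end{equation}
We can pass in the opposite direction by applying
\begin{equation}\label{eq:back}
\Drop(\cE^+,S\cup T,A_T),\qquad\pi_T^{-1},\qquad\Add(\cE,S\cup R,A_T).
\end{equation}

\emph{Step 2: tossing coins.} Fix $T$, and suppose that the current law is $U(\cE-A_T,S\cup R)$. Apply $\Add(\cE,S\cup R,A_T)$ and then $\Drop(\cE,S\cup R,A_T)$. The first sweep returns a bit with mean $b_T$. Given that bit, the law after the second sweep is again $U(\cE-A_T,S\cup R)$. Repeating this therefore gives a $b_T$-coin.

We get an $a_T$-coin in the same way, by applying $\pi_T$, $\Add(\cE^+,S\cup T,A_T)$, $\Drop(\cE^+,S\cup T,A_T)$ and $\pi_T^{-1}$. If $S\cup T$ is not feasible for $\cE^+$, then $a_T=0$ and no sweep is needed. In both cases, the law of the matching given all bits seen so far is unchanged.

Now suppose that the current law is $\Uin$. Apply $\Drop(\cE,S\cup R,A_T)$, run Lemma~\ref{lem:quot} with $a=a_T/4$ and $b=b_T$, and then apply $\Add(\cE,S\cup R,A_T)$. This yields a bit with mean $\rho_T/4$. Given all bits seen, the matching again has law $\Uin$. The expected number of sweeps is $O(1)$. If we choose a fresh uniform $T\in\cT$ for each toss, we obtain a $(\rho/4)$-coin with the same properties.

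\emph{Step 3: the procedure $\Remove$.} Choose $T\in\cT$ uniformly and toss the $(\rho_T/4)$-coin, and repeat until it shows $1$. By \eqref{eq:rho}, the expected number of rounds is $4/\rho\le12$. Then apply \eqref{eq:forward} for the accepted $T$.

This $T$ is distributed proportionally to $|\Omega_T|$, and given $T$, the output is uniform on $\Omega_T$. Every member of $\Oout$ lies in the same number of sets $\Omega_T$. So the output has law $\Uout$.

\emph{Step 4: the procedure $\Plant$.} Choose $T$ uniformly among the members of $\cT$ contained in the current matching. Their number is always $p|\cT|$, so given $T$, the matching is uniform on $\Omega_T$. Apply \eqref{eq:back}. The law is now $\Uin$, whatever $T$ was.

Tossing the $(\rho/4)$-coin with probability $4/5$, and a $p$-coin otherwise, gives a coin with mean $b:=(p+\rho)/5\ge1/15$. The known number $a:=p/(5\tau)$ is at most $1/30\le b/2$. By \eqref{eq:rho}, $a/b=r/\tau$. So Lemma~\ref{lem:quot} produces a bit with mean $r/\tau$, and given this bit, the matching still has law $\Uin$. If the bit is $1$, stop. Otherwise, apply $\Remove$. The output has the required law.

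In Steps 3 and 4, the expected number of tosses is $O(1)$. Each toss uses $O(1)$ sweeps in conditional expectation given the earlier tosses. This gives the constant $K$. Outside the sweeps, the matching changes only through relabellings. There are at most as many relabellings as sweeps, and each changes at most $4k$ pairs.
\end{proof}

\subsection{Sweeps from repairs}

\begin{lemma}\label{lem:sweep}
Let $S$ be feasible for $\cD\subseteq\cC$, with $|S|\le L-k$. Suppose that repairs are available for the exposed matching $S$. Then $\Add(\cD,S,A)$ and $\Drop(\cD,S,A)$ can each be carried out with at most $7\lambda|A|$ repairs in expectation. Every such repair receives the input law that it expects.
\end{lemma}

\begin{proof}
Let $C_1,\dots,C_s$ be the members of $\cD$ that meet $A$, in lexicographic order, and put $\cE_i:=(\cD-A)\cup\{C_1,\dots,C_i\}$. Call $i$ \emph{active} if $C_i$ is active for $(\cE_{i-1},S)$. In that case, let $p_i$, $\tau_i$ and $r_i$ be the corresponding values of $p$, $\tau$ and $r$. If $i$ is not active, then $\Omega(\cE_{i-1},S)=\Omega(\cE_i,S)$.

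If $j<i$ and $C_j\setminus S=C_i\setminus S$, then $C_j\subseteq S\cup C_i$, so $i$ is not active. Active indices therefore have distinct residuals, and
\begin{equation}\label{eq:active}
\sum_{i\text{ active}}p_i\le\lambda|A| .
\end{equation}

\emph{The sweep $\Add$.} For $i=1,\dots,s$, if the current matching contains $C_i$, apply $\Remove$ for $(\cE_{i-1},S)$ and $C_i$. Return $1$ if no repair was made.

We claim that after step $i$ the law is $U(\cE_i,S)$, given the outcomes of the first $i$ tests. Suppose that this holds for $i-1$. If test $i$ is negative, the conditional law is already $U(\cE_i,S)$. If it is positive, then $i$ is active and the conditional law is $\Uin$, which $\Remove$ turns into $U(\cE_i,S)$. This proves the claim, and hence the stated property of $\Add$. An active test is positive with probability $r_i\le2p_i$, so \eqref{eq:active} bounds the expected number of repairs.

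\emph{The sweep $\Drop$.} Mark each active $i$ independently with probability $\tau_i$. For $i=s,\dots,1$, if $i$ is marked, apply $\Plant$ for $(\cE_{i-1},S)$ and $C_i$.

Suppose that the law before step $i$ is $U(\cE_i,S)$. If $i$ is not active, this is already $U(\cE_{i-1},S)$. If $i$ is active, then the matching is independent of the mark at $i$, so the law after step $i$ is
\[
(1-\tau_i)\Uout+\tau_i\Big(\frac{r_i}{\tau_i}\Uin+\Big(1-\frac{r_i}{\tau_i}\Big)\Uout\Big)=r_i\Uin+(1-r_i)\Uout=U(\cE_{i-1},S).
\]
Since $\tau_i\le7p_i$, the bound on the expected number of repairs again follows from \eqref{eq:active}.
\end{proof}

\subsection{Closing the recursion}

Assign level $0$ to the $N$ sweeps in Definition~\ref{def:process}. A sweep of level $j<h$ is carried out by Lemmas~\ref{lem:sweep} and~\ref{lem:repair}, and the sweeps called by its repairs have level $j+1$. A sweep of level $j$ has $|S|\le jk$, so the size conditions of both lemmas hold.

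A sweep of level $h$ is carried out by rejection. It first computes its bit, if it is an $\Add$. It then draws uniformly random perfect matchings containing $S$ until one is feasible for the target family. By Lemma~\ref{lem:lll}~(iii), the expected number of draws is at most $(1-2\lambda)^{-N}\le e^{4\lambda N}$.

By downward induction on the level, every sweep terminates almost surely and has the properties stated in Section~\ref{sec:space}. The repair process therefore outputs an exactly uniform feasible perfect matching.

Put $\gamma:=28Kk\lambda$, and choose $c$ so small that $\gamma\le e^{-400}$. Given the correct input law, a sweep of level $j<h$ directly causes at most $7\lambda|A|K\le\gamma$ sweeps of level $j+1$ in expectation. Let $n_j$ be the expected total number of sweeps of level $j$. Every sweep receives the correct input law, and those of level $0$ have $|A|=1$. By linearity of expectation,
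\begin{equation}\label{eq:levels}
n_0=N,\qquad n_j\le7K\lambda N\gamma^{j-1}\le N\gamma^j\quad(1\le j\le h).
\end{equation}

\subsection{Running time}

We claim that a sweep of level $j<h$, together with its repairs but without the sweeps that these call, takes expected time $(j+1)(kQ)^{O(1)}$.

Store the current matching and $S$ as arrays of partners. Store each block or side as an array in which the free half-edges come first. Then choosing $T$, computing $p$ and applying $\pi_T$ take $k^{O(1)}$ steps.

The family $\cD$ in a sweep of level $j$ arises from some $\cC_i$ by $j$ deletions. Each deletion removes the constraints that meet a set of at most $4k$ half-edges and lie beyond a given place in the lexicographic order. So membership in $\cD$ can be tested in $(j+1)k^{O(1)}$ steps. Feasibility of $S\cup C$ or $S\cup T$ is decided by running the checking algorithm at the half-edges of $C\setminus S$ or $T$.

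In $\Add$, we do not scan $C_1,\dots,C_s$. We run the checking algorithm at the half-edges of $A$, repair the first violated member of $\cD$, and repeat.

In $\Drop$, we generate the marks as follows. For each $x\in A$, perform a Poisson number of independent trials, with mean $7Q$. In one trial, run the checking algorithm at $x$ on a fresh uniformly random completion of $S$, exposing partners only when they are looked up. Then pick a uniform number in $\{1,\dots,Q\}$, and mark the constraint at that position of the resulting list, if there is one.

A constraint $C$ that covers $x$, with $C\cup S$ a matching, then receives a Poisson number of marks with mean $7p_S(C\setminus S)$. These numbers are independent for different constraints. Keep the marks on $C$ only if $C$ is an active $C_i$ and $x$ is the first half-edge of $A$ that it covers. Each active $i$ is then marked independently with probability $1-e^{-7p_i}=\tau_i$. This proves the claim.

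By \eqref{eq:levels}, the sweeps of level less than $h$ take expected time $N(kQ)^{O(1)}$ in total.

\subsection{Proof of Theorem~\ref{thm:main}}

Existence is Lemma~\ref{lem:lll}~(iii).

(i) Run the repair process, but stop and report failure if a sweep of level $h$ is called. By \eqref{eq:levels}, this happens with probability at most $N\gamma^h\le Ne^{-h}$. Otherwise the output agrees with that of the exact process.

(ii) The condition on $h$ gives $\gamma^h\le N^{-400}e^{-4\lambda N}$. One draw at level $h$, including its feasibility test, costs at most $N^2(kQ)^{O(1)}$ steps. So the sweeps of level $h$ take expected time at most
\[
N\gamma^h\cdot e^{4\lambda N}\cdot N^2(kQ)^{O(1)}\le(kQ)^{O(1)},
\]
and they change at most $N^2\gamma^h\le1$ pairs in expectation. By Lemma~\ref{lem:repair} and \eqref{eq:levels}, all other steps change at most $4k\sum_{j\ge1}n_j=O(k\lambda N)$ pairs in expectation.

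(iii) In the exact process, the $N$ sweeps of level $0$ return independent bits. The $i$th bit has mean
\[
q_i=Z(\cC_i,\emptyset)/Z(\cC_{i-1},\emptyset)\ge1-2\lambda\ge\tfrac12 .
\]
The number of feasible perfect matchings is $Z(\emptyset,\emptyset)\prod_iq_i$, and the first factor is explicit.

Run the process $t:=\lceil100N/\varepsilon^2\rceil$ times, and replace each $q_i$ by its empirical mean. The resulting estimate is unbiased, with relative variance
\[
\prod_{i=1}^N\Big(1+\frac{1-q_i}{tq_i}\Big)-1\le e^{N/t}-1\le\frac{\varepsilon^2}{50}.
\]
By Chebyshev's inequality, it is within a factor $1\pm\varepsilon$ of its mean with probability at least $49/50$.

If the condition of (ii) does not hold, use the stopped process from (i). Since $e^{-h}\le\varepsilon/N$, the probability that some run fails is at most $tN\gamma^h\le tN(\varepsilon/N)^{400}\le1/8$.\hfill$\square$

\subsection{Proof of Proposition~\ref{prop:hard}}

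For a graph $H$, put $Z_H(z):=\sum_Iz^{|I|}$, where $I$ ranges over the independent sets. Sly and Sun \cite{SS} proved the following for fixed $\Delta\ge3$ and $z>(\Delta-1)^{\Delta-1}/(\Delta-2)^\Delta$: unless $\mathrm{NP}=\mathrm{RP}$, there is no fully polynomial randomised approximation scheme for $Z_H(z)$ on $\Delta$-regular graphs. Fix $\Delta\ge\max\{8,16/\lambda\}$, and put $\theta:=4/\Delta$. Then $z:=\theta/(1-\theta)=4/(\Delta-4)$ exceeds this threshold.

Let $H$ be $\Delta$-regular on $\{1,\dots,v\}$. Take a bipartite block with sides of size $n$, where $n$ is a multiple of $\Delta$ that is much larger than $v^2$. Choose half-edges $x_1,\dots,x_v$ on one side, and a set $Y$ of $\theta n$ half-edges on the other. Forbid $\{x_iy,x_jy'\}$ whenever $ij$ is an edge of $H$ and $y,y'\in Y$ are distinct.

With nothing exposed, $x_i$ has load at most $\Delta\theta^2=16/\Delta$, and each $y\in Y$ has load $O(v/n)$. So the family is $(\lambda,0)$-light.

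In a uniformly random perfect matching, the set of $i$ for which $x_i$ is paired into $Y$ equals a given set $I$ with probability $(1+O(v^2/n))\,\theta^{|I|}(1-\theta)^{v-|I|}$. The number of feasible perfect matchings is therefore
\[
(1+O(v^2/n))\,n!\,(1-\theta)^vZ_H(z).
\]
Taking $n$ of order $v^2/\varepsilon$, an approximation scheme for this number would give one for $Z_H(z)$.\hfill$\square$

\end{document}
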